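\documentclass[11pt]{amsart}
\usepackage[top=2.5cm,bottom=2.5cm,left=3cm,right=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,microtype,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\SL}{\widetilde{SL}_2(\R)}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\fn}[1]{\lVert#1\rVert_{\F}}
\title{Sharp Hausdorff--Young inequalities on locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $C_p$ be the Babenko--Beckner constant and $n(G)$ the noncompact dimension of a locally compact group $G$. We show that the best constant in the Hausdorff--Young inequality on $G$ is $C_p^{n(G)}$ for every $G$ when $1\le p\le 3/2$, and for all $1\le p\le2$ on a class containing every amenable group and every linear Lie group. We also show that the local constant of every Lie group is $C_p^{\dim G}$ for all $1\le p\le2$, which answers a question of Cowling, Martini, M\"uller and Parcet.
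\end{abstract}
\maketitle

\section{Introduction}

\subsection{Introduction and main results}
Let $1\le p\le2$ and $1/p+1/q=1$. By the theorem of Babenko \cite{Bab} and Beckner \cite{Bec}, the Fourier transform from $L_p(\R^d)$ to $L_q(\R^d)$ has norm $C_p^d$, where
\[
 C_p=\big(p^{1/p}q^{-1/q}\big)^{1/2}.
\]
On a locally compact group $G$, with left regular representation $\lambda$ and modular function $\Delta$, the transform $\F_pf=\lambda(f)\Delta^{1/q}$ of Kunze \cite{Kun} and Terp \cite{Ter} maps $L_p(G)$ to the noncommutative space $L_q(\widehat G)$ of the group von Neumann algebra. We denote its norm by $H_p(G)$, and its norm on the functions supported in a set $U$ by $H_p(G;U)$.

Klein and Russo \cite{KR} obtained sharp bounds for the Weyl transform and for Heisenberg groups when $q$ is an even integer. Qiu and Xiong \cite{QX} recently treated all exponents for quantum euclidean spaces, Heisenberg groups and the affine group, and suggested that their method should reach other groups. Wu and Yang \cite{WY1} then computed $H_p(G)$ for simply connected completely solvable Lie groups and for connected semisimple Lie groups with finite center. They also found the sharp Young constant of every second countable group \cite{WY2}. By \cite[Proposition 2.2]{CMMP}, this gives the upper bound in the theorem below for such groups when $q$ is even.

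Let $G_0$ be the identity component of $G$ and $K$ a maximal compact subgroup of $G_0$. Then $G_0/K$ is homeomorphic to a euclidean space \cite{Iwa}. Its dimension $n(G)$ is the \emph{noncompact dimension} of $G$.

\begin{theorem}\label{main}
Let $G$ be a locally compact group and $1\le p\le2$. Then $H_p(G)\ge C_p^{n(G)}$, and
\begin{equation}\label{eq:main}
 H_p(G)=C_p^{n(G)}
\end{equation}
in each of the following cases:
\begin{enumerate}
\item[(i)] $p\le3/2$;
\item[(ii)] $G_0$ has a closed connected amenable subgroup $S$ with $G_0/S$ compact.
\end{enumerate}
\end{theorem}

Condition (ii) holds for all amenable groups. It holds for a Lie group whenever the quotient of $G_0$ by its radical has finite center, in particular for all linear Lie groups: take for $S$ the preimage of the solvable Iwasawa factor. So (ii) covers all the groups in \cite{QX,WY1}. The inequality of \cite{QX} on $\R^d_\theta$ is recovered from the functions $f(\xi)\bar z$ on the group $\R^d\times\mathbb T$ with product $(\xi,z)(\eta,w)=(\xi+\eta,zwe^{\frac i2\langle\xi,\theta\eta\rangle})$.

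Cowling, Martini, M\"uller and Parcet \cite[Theorem 1.3]{CMMP} proved that $H_p(G;U)\ge C_p^{\dim G}$ for every neighborhood $U$ of the identity in a Lie group, and asked whether equality holds in the limit as $U$ shrinks. This was known for tori, for central functions on compact connected groups, and for even $q$; see \cite{CMMP,BBBCF}. Our second result gives the full answer.

\begin{theorem}\label{local}
Let $G$ be a Lie group and $1\le p\le2$. Let $U_\delta$ be the ball of radius $\delta$ about the identity for a left invariant Riemannian metric. There is $c<\infty$ such that, for all $\delta>0$,
\[
 C_p^{\dim G}\le H_p(G;U_\delta)\le C_p^{\dim G}+c\,\delta^{1/4}.
\]
\end{theorem}

\subsection{Proof strategy}
The flow of \cite{QX} localizes $f$ by Gaussian windows along a homomorphism $G\to\R^d$. A general group has too few homomorphisms, and we use two substitutes.

Near the identity, a coordinate map is almost a homomorphism. This allows us to pass from scale $\delta$ to scale $\delta^{4/3}$ with error $O(\delta^{1/4})$. Iterating, in the spirit of the induction on scales in \cite{BBBCF}, we obtain Theorem~\ref{local} and a version of it relative to a normal subgroup.

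The global problem reduces to extensions with quotient $\R$ or $\SL$, the universal cover of $SL_2(\R)$. Here we show that an extremizing sequence can be chosen to concentrate at one point of the quotient, where the local result applies. If the limiting mass generates a nontrivial amenable subgroup, we localize further along a homomorphism of that subgroup. If it generates a nonamenable one, we test the second variation against the coordinates of a harmonic cocycle and reach a contradiction. This step resembles the proof of \.Zuk's criterion for property (T) \cite{Zuk}.

\subsection{The remaining range}
One expects \eqref{eq:main} for all $G$ and all $p$. We have not proved it when $3/2<p<2$ and (ii) fails, the basic example being $\SL$. The restriction comes only from Lemma~\ref{chain}, which needs $|t|^{q-2}$ to be convex. Since $C_{3/2}=(3/4)^{1/6}$, interpolation between (i) and the Plancherel theorem gives, for every $G$ and $3/2<p<2$,
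\[
 C_p^{n(G)}\le H_p(G)\le(3/4)^{(\frac1p-\frac12)n(G)}\le(1.0013\,C_p)^{n(G)}.
\]

\medskip
\noindent{\bf Organization.}
Section~\ref{sec-pre} describes the Fourier norm through positive definite kernels, and Section~\ref{sec-nc} contains the noncommutative inequalities. Theorem~\ref{local} is proved in Section~\ref{sec-local}, extensions are treated in Section~\ref{sec-ext}, and Theorem~\ref{main} is proved in Section~\ref{sec-global}.

All the constants equal $1$ at $p=1$ and $p=2$. From now on $1<p<2$, and
\[
 \beta=\frac1p-\frac12=\frac12-\frac1q,\qquad \gamma(t)=e^{-\pi|t|^2},\qquad
 \widehat w(\xi)=\int_{\R^d}w(t)e^{-2\pi it\cdot\xi}\,dt.
\]
Haar measures are left invariant. Their normalization does not affect $H_p$.

\section{The Fourier norm on a locally compact group}\label{sec-pre}

\subsection{Positive definite kernels}
Write $\fn f=\norm{\F_pf}_q$, and let $A(G)$ be the Fourier algebra. We realize the spaces $L_r(\widehat G)$ as spaces of closed operators on $L_2(G)$ and use the following standard facts; see \cite{Hil,Ter} and \cite[Section 2]{CMMP}.

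The map $\F_2$ is unitary, $\fn f\le\norm f_p$, and $\F_p(C_c(G))$ is dense in $L_q(\widehat G)$. H\"older's inequality holds. The norm $\fn\cdot$ is a complex interpolation norm between $A(G)$ and the bounded convolutors of $L_2(G)$. Hence it is invariant under left translations, and
\begin{equation}\label{mult}
 \fn{mf}\le\fn f
\end{equation}
if $m$ is a coefficient of a unitary representation with respect to unit vectors.

The positive elements of norm one in $L_1(\widehat G)$ are operators $A_\varphi$ indexed by the positive definite $\varphi\in A(G)$ with $\varphi(e)=1$. The kernel of $A_\varphi$ is $\varphi(xy^{-1})$. More precisely, if $\varphi=\langle U(\cdot)v,v\rangle$ with $U$ a unitary representation, then
\begin{equation}\label{form}
 \norm{A_\varphi^{1/2}f}_2=\Big\lVert\int_Gf(y)U(y)^{-1}v\,dy\Big\rVert,\qquad f\in L_1\cap L_2(G).
\end{equation}
The left bounded vectors form a core for $A_\varphi^{1/2}$ by construction, and so does $C_c(G)$ by \cite[Theorem VI.1.26]{Tak}.

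\begin{lemma}\label{kernel}
For $f\in L_1\cap L_2(G)$ we have $\fn f=\sup_\varphi\norm{A_\varphi^\beta f}_2$.
\end{lemma}
\begin{proof}
The moduli of the unit vectors $T\in L_{1/\beta}(\widehat G)$ are exactly the operators $A_\varphi^\beta$. By the spectral theorem and \eqref{form},
\[
 \norm{Tf}_2=\norm{A_\varphi^\beta f}_2\le\norm f_1^{2\beta}\norm f_2^{1-2\beta}.
\]
So both sides of the identity $T\cdot\F_pf=\F_2(Tf)$ are bounded bilinear maps of $(T,f)$. The identity holds for $T=\lambda(k)\Delta^\beta$ and $k,f\in C_c(G)$, since $\Delta^\beta\lambda(f)=\lambda(\Delta^\beta f)\Delta^\beta$. By density it always holds. Finally, $\norm y_q=\sup_T\norm{Ty}_2$ for $y\in L_q(\widehat G)$.
\end{proof}

We will combine this formula with the three lines theorem in the following form. Let $A\ge0$ be self-adjoint on $L_2(G)$. Let $F$ be a bounded continuous $L_2(G)$-valued function on $0\le\Rea\zeta\le\frac12$, holomorphic inside. Then
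\begin{equation}\label{three}
 \norm{A^\beta F(\beta)}_2\le\Big(\sup_{\Rea\zeta=0}\norm{F(\zeta)}_2\Big)^{1-2\beta}
 \Big(\sup_{\Rea\zeta=1/2}\norm{A^{1/2}F(\zeta)}_2\Big)^{2\beta}.
\end{equation}
To see this, consider $\langle F(\zeta),A^{\bar\zeta}\eta\rangle$ for $\eta$ in the spectral subspaces of the intervals $[1/k,k]$.

\subsection{Passing to a subgroup}
The next comparison is used by Wu and Yang \cite{WY1}, and its analogue for Young's inequality is due to Satomi \cite{Sat}. Lemma~\ref{kernel} gives a short proof.

\begin{proposition}\label{subgroup}
If $S$ is a closed subgroup of a connected Lie group $G$, then $H_p(G)\le H_p(S)$. If $S$ is an open subgroup of a locally compact group $G$, then $H_p(G)=H_p(S)$, and the Fourier norms of $G$ and $S$ agree on $L_p(S)$.
\end{proposition}
\begin{proof}
In both cases there are a Borel transversal $Z$ and a measure $\nu$ on $Z$ such that $(s,z)\mapsto sz$ identifies $ds\,d\nu$ with the Haar measure of $G$. By density, it suffices to treat finite sums $f(sz)=\sum_j1_{Z_j}(z)k_j(s)$, with $Z_j$ disjoint of finite measure and $0\ne k_j\in C_c(S)$.

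Fix $A=A_\varphi$. The restriction $\varphi|_S$ lies in $A(S)$ and defines an operator $A_0$ on $L_2(S)$. Since $U(sz)^{-1}=U(z)^{-1}U(s)^{-1}$, formula \eqref{form} gives
\[
 \norm{A^{1/2}f}_2\le\sum_j\nu(Z_j)\norm{A_0^{1/2}k_j}_2.
\]
By the core property, this extends to all $k_j$ in the domain of $A_0^{1/2}$. For $\varepsilon>0$ put $B=A_0+\varepsilon$, $a_j=\norm{B^\beta k_j}_2$, $I=\sum_j\nu(Z_j)a_j^p$, and
\[
 F(\zeta)=\sum_j1_{Z_j}\,a_j^{p(\zeta-\beta)}B^{\beta-\zeta}k_j.
\]
The two suprema in \eqref{three} are at most $I^{1/2}$ and $I$, so $\norm{A^\beta f}_2^p\le I$. Letting $\varepsilon\to0$ and using Lemma~\ref{kernel} on both groups, we get
\[
 \fn f^p\le\sum_j\nu(Z_j)\fn{k_j}^p\le H_p(S)^p\norm f_p^p.
\]
If $S$ is open, a positive definite function in $A(S)$ extends by zero to one in $A(G)$, and $A_0$ is then a direct summand of $A$. This gives the reverse inequalities.
\end{proof}

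\section{Noncommutative inequalities}\label{sec-nc}

Our starting point is the Hessian comparison of Qiu and Xiong \cite[Lemma 3.4]{QX}. If $\mathcal M$ is a semifinite von Neumann algebra and $\Omega(Y)=\norm Y_q^p$, then
\begin{equation}\label{hessian}
 D^2\Omega(Y)[X,X]\ge(p-1)D^2\Omega(Y)[iX,iX],\qquad X,Y\in L_q(\mathcal M),\ Y\ne0.
\end{equation}
Their flow argument also applies to operator-valued functions, as we now recall.

\begin{lemma}\label{vector}
For $F\in L_p(\R^d;L_q(\mathcal M))$ we have
$\norm{\widehat F}_{L_q(\R^d;L_q(\mathcal M))}\le C_p^d\norm F_{L_p(\R^d;L_q(\mathcal M))}$.
\end{lemma}
\begin{proof}
Interpolation gives the inequality with constant $1$, so we may take $F\ne0$ smooth with compact support. Let $F_{a,b}=Fe^{-a|t|^2+b\cdot t}$. Let $Y$, $X_j$, $Z_j$ be the Fourier transforms of $F_{a,b}$, $t_jF_{a,b}$, $t_j^2F_{a,b}$, viewed in $L_q(L_\infty(\R^d)\overline\otimes\mathcal M)$, and put $V(a,b)=\Omega(Y)$. Multiplying $F_{a,b}$ by $e^{irt_j}$ only translates $Y$. Differentiating twice in $r$ gives $D^2\Omega(Y)[iX_j,iX_j]=D\Omega(Y)[Z_j]$. By \eqref{hessian},
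\[
 \sum_j\partial_{b_j}^2V=\sum_j\big(D^2\Omega(Y)[X_j,X_j]+D\Omega(Y)[Z_j]\big)
 \ge p\sum_jD\Omega(Y)[Z_j]=-p\,\partial_aV.
\]
As $V$ grows at most exponentially in $b$, the maximum principle bounds $V(0,0)$ by the heat extension of $V(a,\cdot)$ at time $a/p$ and position $0$. With $b=2as$, this reads
\[
 \norm{\widehat F}_q^p\le\Big(\frac{pa}\pi\Big)^{d/2}\int_{\R^d}\big\lVert(Fe^{-a|\cdot-s|^2})^{\wedge}\big\rVert_q^p\,ds.
\]
By the inequality with constant $1$, replacing $F$ by the constant $F(s)$ in the integrand changes the right side by $o(1)$ as $a\to\infty$. After this replacement it equals $C_p^{dp}\norm F_p^p$.
\end{proof}

\begin{proposition}\label{window}
Let $G$ be a connected Lie group, $f\in L_p(G)$, and $u:G\to\R^d$ a Borel map bounded on $\supp f$. For every Schwartz function $W$,
\[
 \Big(\int_{\R^d}|\widehat W(\xi)|^q\fn{e^{2\pi i\xi\cdot u}f}^q\,d\xi\Big)^{1/q}
 \le C_p^d\Big(\int_{\R^d}\fn{W(u-a)f}^p\,da\Big)^{1/p}.
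\]
\end{proposition}
\begin{proof}
The von Neumann algebra of a connected group is semifinite \cite{Dix}, so $L_q(\widehat G)$ is isometric to a tracial $L_q$-space. Apply Lemma~\ref{vector} to $F(t)=\F_p(W(u+t)f)$, for which $\widehat F(\xi)=\widehat W(\xi)\F_p(e^{2\pi i\xi\cdot u}f)$.
\end{proof}

The next lemma is a chain rule inequality of the kind found in \cite{HT,JW}. Let $\alpha$ be a continuous affine isometric action of $G$ on a separable real Hilbert space $\mathcal H$, with linear part $\rho$. Given $v_1,v_2\in\mathcal H$, put
\begin{equation}\label{cocycle}
 b(g)=\alpha(g)v_2-v_1,\qquad b'(g)=\alpha(g^{-1})v_1-v_2,\qquad \psi=\norm b^2=\norm{b'}^2.
\end{equation}
Let $b_j$ and $b_j'$ be the coordinates of $b$ and $b'$ in an orthonormal basis.

\begin{lemma}\label{chain}
Let $G$ be unimodular with Plancherel trace $\tau$, and let $q\ge3$. For a bounded $f$ with compact support, put $x=\lambda(f)$, $y_j=\lambda(b_jf)$ and $z_j=\lambda(b_j'f)$. Then
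\[
 2(p-1)\Rea\tau\big(|x|^{q-2}x^*\lambda(\psi f)\big)
 \le\sum_j\tau(|x|^{q-2}y_j^*y_j)+\sum_j\tau(|x^*|^{q-2}z_jz_j^*).
\]
\end{lemma}
\begin{proof}
For $i,k\in\{1,2\}$ put $c_{ik}(g)=\alpha(g)v_k-v_i$, so that $c_{il}(gh)=c_{ik}(g)+\rho(g)c_{kl}(h)$. The convolution algebra of bounded compactly supported functions $F:G\to M_2(\mathbb C)$ acts on $\mathcal K=L_2(G;M_2(\mathbb C)\otimes_\R\mathcal H)$. It acts on the right by convolution, and on the left by
\[
 (F\cdot\eta)(g)=\int_GF(h)\rho(h)\eta(h^{-1}g)\,dh.
\]
The formula $(\partial F)_{ik}=F_{ik}c_{ik}$ defines a derivation with values in $\mathcal K$.

Take $F$ with $F_{11}=F_{22}=0$, $F_{12}=f$ and $F_{21}(g)=\overline{f(g^{-1})}$. Then $\lambda$ maps $F$ and the $j$-th coordinate of $\partial F$ to
\[
 X=\begin{pmatrix}0&x\\x^*&0\end{pmatrix},\qquad Y_j=\begin{pmatrix}0&y_j\\z_j^*&0\end{pmatrix}.
\]
The left and right actions of $F$ are commuting bounded self-adjoint operators $L$ and $R$. The antiunitary involution $(\mathcal J\eta)_{ik}(g)=-\rho(g)\overline{\eta_{ki}(g^{-1})}$ exchanges them and fixes $\partial F$. Hence
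\begin{equation}\label{LR}
 \langle|L|^{q-2}\partial F,\partial F\rangle=\langle|R|^{q-2}\partial F,\partial F\rangle
 =\sum_j(\mathrm{Tr}\otimes\tau)(|X|^{q-2}Y_j^*Y_j),
\end{equation}
and this is the right side of the asserted inequality.

Let $P$ be a real polynomial with $P(0)=0$, and let $P^{[1]}$ be its divided difference. The Leibniz rule gives $\partial P(F)=P^{[1]}(L,R)\partial F$. Taking the inner product with $\partial F$, we obtain
\[
 (\mathrm{Tr}\otimes\tau)\left(P(X)\begin{pmatrix}0&\lambda(\psi f)\\\lambda(\psi f)^*&0\end{pmatrix}\right)
 =\langle P^{[1]}(L,R)\partial F,\partial F\rangle.
\]
Both sides are continuous for $C^1$ convergence of $P$ on a large interval, because $X\in L_2\cap L_\infty$. So the identity holds for $P(t)=t|t|^{q-2}$. Its left side is then $2\Rea\tau(|x|^{q-2}x^*\lambda(\psi f))$. Since $|t|^{q-2}$ is convex,
\[
 P^{[1]}(s,t)=(q-1)\int_0^1|rs+(1-r)t|^{q-2}\,dr\le\frac{q-1}2\big(|s|^{q-2}+|t|^{q-2}\big).
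\]
The lemma follows from \eqref{LR} and $(p-1)(q-1)=1$.
\end{proof}

\section{The local inequality}\label{sec-local}

Let $G$ be a connected Lie group, $N$ a closed normal subgroup, and $\pi:G\to Q=G/N$ the quotient map. Functions on $Q$ are regarded as functions on $G$. Let $d=\dim Q$, choose $X_1,\dots,X_d\in\mathfrak g$ projecting to a basis of $\mathfrak q$, and put
\[
 \sigma(t)=\exp(t_1X_1)\cdots\exp(t_dX_d).
\]
Let $u$ be the inverse of $\pi\circ\sigma$ near the identity, and let $B_\delta=\{|u|<\delta\}\subset Q$. In the coordinates $n\sigma(t)$, the Haar measure of $G$ is $J(t)\,dn\,dt$ with $J$ smooth and positive. We normalize $dn$ so that $J(0)=1$. The gradient $\nabla$ on $G$ refers to a left invariant metric. In this section $\delta$ is small, and $c$ denotes constants depending only on $p$ and these choices.

\subsection{Auxiliary results}
\begin{lemma}\label{almost}
If $f\in L_p(G)$ is supported in $\pi^{-1}(B_\delta)$ and $\xi\in\R^d$, then
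\[
 \fn f\le\fn{e^{2\pi i\xi\cdot u}f}+c\big(\delta^{1/4}+|\xi|\delta^{7/4}\big)\norm f_p.
\]
\end{lemma}
\begin{proof}
Put $E=B_{\delta^{3/4}}$ and $\eta=1_Ee^{-2\pi i\xi\cdot u}$. The function
$m(g)=|E|^{-1}\int_Q\eta(gy)\overline{\eta(y)}\,dy$
is positive definite with $m(e)=1$. Let $g\in B_\delta$. For $y\in E$ we have
\[
 |u(gy)-u(g)-u(y)|\le c|u(g)||u(y)|\le c\delta^{7/4}.
\]
In particular, $gy\in E$ for all $y\in E$ outside a set of measure at most $c\delta^{1/4}|E|$. Thus
\[
 |1-m(g)e^{2\pi i\xi\cdot u(g)}|\le c\big(\delta^{1/4}+|\xi|\delta^{7/4}\big).
\]
Now use $\fn f\le\fn{me^{2\pi i\xi\cdot u}f}+\norm{(1-me^{2\pi i\xi\cdot u})f}_p$ and \eqref{mult}.
\end{proof}

Fix an even positive definite $\chi\in C_c^\infty(-1,1)$ with $\chi(0)=1$. Put $\ell=\delta^{3/2}$ and
\[
 \chi_\delta(t)=\chi(\delta^{1/8}t),\qquad w=\gamma\chi_\delta,\qquad
 W(t)=\prod_{j=1}^d\frac{w(t_j/\ell)}{\ell^{1/p}\norm w_p}.
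\]
Then $\norm W_p=1$, $W$ is supported in $[-\delta^{11/8},\delta^{11/8}]^d$, and $\norm{w-\gamma}_p\le c\delta^{1/4}$. Since $\norm\gamma_q=C_p\norm\gamma_p$ on $\R$, the classical Hausdorff--Young inequality gives
\begin{equation}\label{W}
 C_p^d-c\delta^{1/4}\le\norm{\widehat W}_q\le1,\qquad
 \norm{\,|\xi|\widehat W}_q\le c\norm{\nabla W}_p\le c\delta^{-3/2}.
\end{equation}
The next lemma is a variant of the Kato--Seiler--Simon estimate for crossed products in \cite{WY1}.

\begin{lemma}\label{product}
Let $k\in C_c(N)$, $|a|<\delta$ and $h(n\sigma(t))=J(t)^{-1}k(n)W(t-a)$. Then
\[
 \fn h\le\big(C_p^dH_p(N)+c\delta^{1/4}\big)\norm k_p.
\]
\end{lemma}
\begin{proof}
Fix $A=A_\varphi$ and let $A_0$ correspond to $\varphi|_N$. Consider a function
$g(n\sigma(t))=J(t)^{-1}k(n)\prod_jw_j(t_j)$, with $w_j$ bounded and supported near $0$. The vector in \eqref{form} is
\[
 T_d\cdots T_1\int_Nk(n)U(n)^{-1}v\,dn,\qquad T_j=\int_\R w_j(t)U(\exp(-tX_j))\,dt.
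\]
By the spectral theorem $\norm{T_j}\le\norm{\widehat w_j}_\infty$. Hence
\begin{equation}\label{prod}
 \norm{A^{1/2}g}_2\le\norm{A_0^{1/2}k}_2\prod_j\norm{\widehat w_j}_\infty,
\end{equation}
and this extends to all $k$ in the domain of $A_0^{1/2}$.

For $\varepsilon>0$ put $B=A_0+\varepsilon$ and $\kappa(\zeta)=(\frac12+\varepsilon-\zeta)/(\frac1q+\varepsilon)$. Define $\gamma_\zeta$ by $\widehat\gamma_\zeta=\gamma^{\kappa(\zeta)}$, and set
\[
 F(\zeta)(n\sigma(t))=J(t)^{-1}(B^{\beta-\zeta}k)(n)\prod_j(\gamma_\zeta\chi_\delta)\Big(\frac{t_j-a_j}\ell\Big).
\]
Then $F(\beta)=\ell^{d/p}\norm w_p^d\,h$. As $\widehat\chi_\delta$ is a probability density, the Fourier transform of $\gamma_\zeta\chi_\delta$ is bounded by $1$. By \eqref{prod}, the second supremum in \eqref{three} is at most $\ell^d\norm{B^\beta k}_2$. The first is at most $(1+c\delta)\ell^{d/2}(2\kappa(0))^{-d/4}\norm{B^\beta k}_2$. As $\varepsilon\to0$ we have $2\kappa(0)\to q$. Since $1-2\beta=2/q$, we obtain
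\[
 \norm{A^\beta h}_2\le(1+c\delta)\Big(\frac{q^{-1/(2q)}}{\norm w_p}\Big)^d\norm{A_0^\beta k}_2
 \le(C_p^d+c\delta^{1/4})H_p(N)\norm k_p.
\]
Lemma~\ref{kernel} and $H_p(N)\le1$ finish the proof.
\end{proof}

\begin{proposition}\label{step}
Let $f\in C_c^\infty(\pi^{-1}(B_\delta))$ and $f_a=W(u-a)f$. Then
\begin{align}
 \fn f&\le\Big(\int_{\R^d}\fn{f_a}^p\,da\Big)^{1/p}+c\delta^{1/4}\norm f_p,\label{descend}\\
 \fn f&\le\big(C_p^dH_p(N)+c\delta^{1/4}\big)\norm f_p+c\delta^{11/8}\norm{\nabla f}_p.\label{bottom}
\end{align}
\end{proposition}
\begin{proof}
Multiply the inequality of Lemma~\ref{almost} by $|\widehat W(\xi)|$ and take $L_q(d\xi)$-norms. Proposition~\ref{window} and \eqref{W} give
\[
 (C_p^d-c\delta^{1/4})\fn f\le C_p^d\Big(\int\fn{f_a}^p\,da\Big)^{1/p}+c\delta^{1/4}\norm f_p.
\]
Since $\fn f\le\norm f_p$, this implies \eqref{descend}.

Next put $k_t(n)=J(t)f(n\sigma(t))$ for $|t|<\delta$, and $k_t=0$ otherwise. Let $h_a$ be the function of Lemma~\ref{product} with $k=k_a$. By the size of $\supp W$,
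\[
 \int\norm{f_a-h_a}_p^p\,da\le c\iint\norm{k_t-k_a}_p^p|W(t-a)|^p\,dt\,da
 \le c\delta^{11p/8}\int\norm{\nabla_tk_t}_p^p\,dt.
\]
The $t$-derivatives of $f(n\sigma(t))$ are combinations of left invariant derivatives of $f$, with bounded coefficients depending only on $t$. So the last integral is at most $c(\norm f_p+\norm{\nabla f}_p)^p$. Also $\int\norm{k_a}_p^p\,da\le(1+c\delta)\norm f_p^p$. Insert $\fn{f_a}\le\fn{h_a}+\norm{f_a-h_a}_p$ in \eqref{descend} and apply Lemma~\ref{product} to obtain \eqref{bottom}.
\end{proof}

\subsection{Main local result}
\begin{theorem}\label{relative}
For small $\delta$, we have $H_p(G;\pi^{-1}(B_\delta))\le C_p^dH_p(N)+c\delta^{1/4}$.
\end{theorem}
\begin{proof}
Call a pair $(r,s)$ of positive numbers \emph{admissible at scale $\delta$} if
\[
 \fn f\le r\norm f_p+s\norm{\nabla f}_p\qquad\text{for all }f\in C_c^\infty(\pi^{-1}(B_\delta)).
\]
The three norms are left invariant, so the inequality then holds on every left translate of $\pi^{-1}(B_\delta)$. Since $11/8>4/3$, each $f_a$ is supported in a left translate of $\pi^{-1}(B_{\delta^{4/3}})$. Moreover, $\nabla u$ is bounded on $\pi^{-1}(B_\delta)$, so
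\[
 \int\norm{f_a}_p^p\,da=\norm f_p^p,\qquad
 \Big(\int\norm{\nabla f_a}_p^p\,da\Big)^{1/p}\le\norm{\nabla f}_p+c\delta^{-3/2}\norm f_p.
\]
By \eqref{descend}, if $(r,s)$ is admissible at scale $\delta^{4/3}$, then $(r+c\delta^{1/4}+cs\delta^{-3/2},s)$ is admissible at scale $\delta$.

Put $\delta_j=\delta^{(4/3)^j}$. Start from \eqref{bottom} at scale $\delta_k$ and apply this rule $k$ times. The pair
\[
 r_k=C_p^dH_p(N)+c\sum_{j=0}^k\delta_j^{1/4}+ck\,\delta_k^{11/8}\delta_{k-1}^{-3/2},\qquad s_k=c\delta_k^{11/8}
\]
is then admissible at scale $\delta$, with $c$ independent of $k$. Here $\sum_j\delta_j^{1/4}\le2\delta^{1/4}$ and $\delta_k^{11/8}\delta_{k-1}^{-3/2}=\delta_{k-1}^{1/3}$. Letting $k\to\infty$ proves the bound for smooth $f$, and density does the rest.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
The lower bound is \cite[Theorem 1.3]{CMMP}. For the upper bound we may assume that $G$ is connected, by Proposition~\ref{subgroup}, and that $\delta$ is small, since $H_p(G)\le1$. Apply Theorem~\ref{relative} with $N=\{e\}$.
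\end{proof}

\section{Extensions with quotient $\R$ or $\SL$}\label{sec-ext}

\subsection{Harmonic analysis on $\SL$}
The group $Q=\SL$ acts on the hyperbolic plane, and hence on the space of half-planes, which carries an invariant measure. Let $\rho$ be its representation on the real $L_2$-space $\mathcal H$ of this measure. The stabilizer of a half-plane is abelian, so $\rho$ is weakly contained in the regular representation $\lambda_Q$. Fix a point $o$ of the plane, let $E_z$ be the set of half-planes containing $z$, and put
\[
 \alpha(g)v=\rho(g)v+1_{E_{go}}-1_{E_o}.
\]
By Crofton's formula \cite{Rob}, $\norm{\alpha(g)0}^2$ is proportional to $\mathrm{dist}(o,go)$. So $\alpha$ is a continuous affine isometric action on $\mathcal H$.

\begin{lemma}\label{dichotomy}
Let $\nu$ be a probability measure on $\SL$ whose support is compact and contains $e$. Let $\Gamma$ be the closed subgroup generated by $\supp\nu$, and assume $\Gamma\ne\{e\}$.
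\begin{enumerate}
\item[(a)] If $\Gamma$ is amenable, it has a nonzero continuous homomorphism to $\R$.
\item[(b)] Otherwise there are $v_1,v_2\in\mathcal H$ such that the maps \eqref{cocycle} satisfy $\int b\,d\nu=\int b'\,d\nu=0$, and $b$ does not vanish identically on $\supp\nu$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The group $\Gamma$ preserves a probability measure on the circle at infinity. If this measure has atoms of mass at least $1/2$, then $\Gamma$ permutes them. If not, $\Gamma$ fixes its conformal barycenter. So $\Gamma$ lies in the stabilizer of a boundary point, of a pair of boundary points, or of an interior point. These stabilizers are $\Z\times(\R\rtimes\R)$, $\R\rtimes\Z$ and $\R$. Each has a subnormal series with factors $\R$ or $\Z$. Take the smallest term of the series that contains $\Gamma$, and restrict its factor map to $\Gamma$.

(b) Let $\check\nu$ be the image of $\nu$ under inversion. The symmetric measure $\check\nu*\nu$ generates the nonamenable group $\Gamma$, so its convolution operator on $L_2(\Gamma)$ has spectral radius less than $1$ \cite{DG}. Thus $\norm{\rho(\nu)}\le\norm{\lambda_Q(\nu)}=\norm{\lambda_\Gamma(\nu)}<1$, and
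\[
 (v_1,v_2)\longmapsto\Big(\int\alpha(g)v_2\,d\nu(g),\int\alpha(g^{-1})v_1\,d\nu(g)\Big)
\]
is a strict contraction. At its fixed point, $b$ and $b'$ have mean zero. If $b$ vanished on $\supp\nu\ni e$, then $v_1=v_2$ would be fixed by $\alpha(\Gamma)$. The orbit $\Gamma o$ would be bounded, so $\Gamma$ would fix an interior point and be abelian.
\end{proof}

\subsection{Main result on extensions}
For $Q=\R$ and simply connected completely solvable $G$ with unimodular kernel, the next theorem is in \cite{WY1}.

\begin{theorem}\label{extension}
Let $G$ be a connected Lie group, $N$ a closed normal subgroup and $Q=G/N$. Suppose that $Q\cong\R$, or that $Q\cong\SL$, $G$ is unimodular and $q\ge3$. Then
\[
 H_p(G)\le C_p^{\dim Q}H_p(N).
\]
\end{theorem}
\begin{proof}
Put $h=C_p^{\dim Q}H_p(N)$. Let $E\subset Q$ be the closure of a nonempty relatively compact open set. We consider bounded compactly supported functions $f$ vanishing outside $\pi^{-1}(E)$, and write $\mu_f=\pi_*(|f|^pdx)$. For a finite positive measure $\mu$ on $E$, put
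\[
 \Lambda(\mu)=\sup\Big\{\limsup_k\fn{f_k}^p:\ \mu_{f_k}\to\mu\text{ weakly}\Big\}.
\]
Diagonal arguments show that this supremum is attained and that $\Lambda$ is upper semicontinuous. Also $\Lambda$ is homogeneous of degree one, $\Lambda(\mu)\le\mu(1)$, and $\fn f^p\le\Lambda(\mu_f)$. If $\mu$ is a Dirac measure, the part of $f_k$ away from its fiber tends to zero in $L_p$. Theorem~\ref{relative} then gives $\Lambda(\mu)\le h^p$.

Let $(\phi_i)_{i\ge1}$ be dense in the unit ball of $C(E;\R)$, and put
\[
 \Xi(\mu)=\sum_i2^{-i}\mu(\phi_i)^2/\mu(1).
\]
Fix $\eta>0$. Let $\mu$ maximize $\Lambda+\eta\Xi$ among the probability measures on $E$, and let $M$ be the maximum. By homogeneity,
\begin{equation}\label{max}
 \Lambda(\mu')+\eta\Xi(\mu')\le M\mu'(1)\qquad\text{for all }\mu'\ne0.
\end{equation}
Put $\Lambda_0=\Lambda(\mu)$. We claim that $\mu$ is a Dirac measure if $\Lambda_0>4\eta$. The claim gives $M\le h^p+5\eta$, so $\fn f^p\le(h^p+5\eta)\norm f_p^p$. As $\eta$ and $E$ are arbitrary, the theorem follows.

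Suppose that $\Lambda_0>4\eta$ and that $\mu$ is not a Dirac measure. Translating $E$, $\mu$ and the $\phi_i$ on the left, we may assume $e\in\supp\mu$. Let $\Gamma\ne\{e\}$ be the closed subgroup generated by $\supp\mu$. Choose $f_k$ with $\mu_{f_k}\to\mu$ and $\fn{f_k}^p\to\Lambda_0$. Note that $\mu_{vf_k}\to|v|^p\mu$ for every continuous $v$.

\smallskip
\emph{Case 1: $\Gamma$ is amenable.} This is always so when $Q\cong\R$. Take a nonzero continuous homomorphism $u:\Gamma\to\R$ and extend it to a continuous function on $Q$. It is not constant on $\supp\mu$.

Let $\xi\in\R$ and $\varepsilon>0$. By amenability, some $m_0\in A(\Gamma)$ of norm one satisfies $|1-m_0|<\varepsilon$ on $\supp\mu$. Every element of $A(\Gamma)$ extends to an element of $A(Q)$ of the same norm \cite{Her}. Let $m$ be such an extension of $m_0e^{-2\pi i\xi u}$. Then $\limsup_k\norm{(1-me^{2\pi i\xi u})f_k}_p\le\varepsilon$. By \eqref{mult}, and since $\varepsilon$ is arbitrary,
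\[
 \liminf_k\fn{e^{2\pi i\xi u}f_k}^p\ge\Lambda_0.
\]
Apply Proposition~\ref{window} with $d=1$ and $W=\gamma/\norm\gamma_p$, so that $\norm{\widehat W}_q=C_p$. Use Fatou's lemma on the left and its reverse on the right, where the integrands are dominated because $u$ is bounded on $E$. We get
\[
 \Lambda_0\le\int_\R\Lambda(\mu_a)\,da,\qquad\mu_a=W(u-a)^p\mu.
\]
Since $\int\mu_a\,da=\mu$, the Cauchy--Schwarz inequality gives $\Xi(\mu)\le\int\Xi(\mu_a)\,da$. Equality would make every $\mu_a$ proportional to $\mu$, which is impossible as $u$ is not constant on $\supp\mu$. So
\[
 M<\int_\R\big(\Lambda(\mu_a)+\eta\Xi(\mu_a)\big)\,da,
\]
contrary to \eqref{max}.

\smallskip
\emph{Case 2: $\Gamma$ is not amenable.} Now $Q\cong\SL$. Put $a_i=\mu(\phi_i)$ and
\[
 \nu=\Big(1-\frac{2\eta}{\Lambda_0}\sum_i2^{-i}a_i(\phi_i-a_i)\Big)\mu,\qquad
 \Theta(v)=\sum_i2^{-i}\mu\big(v(\phi_i-a_i)\big)^2.
\]
As $\Lambda_0>4\eta$, $\nu$ is a probability measure with the same support as $\mu$. For real continuous $v$, we have $\Theta(v)>0$ unless $v$ is constant on this support. If $\norm v_\infty<1$, expanding \eqref{max} at $\mu'=(1+v)\mu$ gives
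\begin{equation}\label{upper}
 \Lambda\big((1+v)\mu\big)\le\Lambda_0\big(1+\nu(v)\big)-\frac{\eta\,\Theta(v)}{1+\mu(v)}.
\end{equation}

For $u\in C(E;\R)$, write $x=\lambda(f_k)$ and $y=\lambda(uf_k)$, and put
\[
 l_k(u)=\frac{\Rea\tau(|x|^{q-2}x^*y)}{\norm x_q^q},\quad
 S_k(u)=\frac{\tau(|x|^{q-2}y^*y)}{\norm x_q^q},\quad
 S_k'(u)=\frac{\tau(|x^*|^{q-2}yy^*)}{\norm x_q^q}.
\]
These sequences are bounded by H\"older's inequality. Let $l$, $S$, $S'$ be their limits along a fixed free ultrafilter. H\"older's inequality also gives, for real $t$,
\[
 \norm{x+ty}_q^2\ge\norm x_q^{2-q}\,\tau\big(|x|^{q-2}|x+ty|^2\big)=\norm x_q^2\big(1+2tl_k(u)+t^2S_k(u)\big).
\]
Hence, for small $t$,
\[
 \Lambda\big((1+tu)^p\mu\big)\ge\Lambda_0\big(1+2tl(u)+t^2S(u)\big)^{p/2}.
\]
Taking adjoints gives the same bound with $S'$ in place of $S$. Compare these bounds with \eqref{upper} for $v=(1+tu)^p-1$. The terms of order $t$ give $l(u)=\nu(u)$ for every $u$. The terms of order $t^2$ then give
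\begin{equation}\label{second}
 \max\{S(u),S'(u)\}\le(p-1)\nu(u^2)-\frac{2p\eta}{\Lambda_0}\Theta(u)\qquad\text{if }\nu(u)=0.
\end{equation}

Take $b$ and $b'$ from Lemma~\ref{dichotomy}(b) for the measure $\nu$. Their coordinates have $\nu$-mean zero, and some $b_j$ is not constant on $\supp\mu$. Summing \eqref{second} over the coordinates, we find
\begin{equation}\label{strict}
 \sum_j\big(S(b_j)+S'(b_j')\big)<2(p-1)\nu(\psi)=2(p-1)l(\psi).
\end{equation}
On the other hand, Lemma~\ref{chain}, applied to $\alpha\circ\pi$, says that
\begin{equation}\label{opposite}
 \sum_j\big(S_k(b_j)+S_k'(b_j')\big)\ge2(p-1)l_k(\psi)\qquad\text{for every }k.
\end{equation}
It remains to pass to the limit in this sum. The quadratic form $S_k$ satisfies $0\le S_k(u)\le\norm{uf_k}_p^2/\fn{f_k}^2$. With independent random signs $\epsilon_j$, Minkowski's inequality for $p\le2$ gives
\[
 \sum_{j=J}^{J'}S_k(b_j)=\mathbb E\,S_k\Big(\sum_{j=J}^{J'}\epsilon_jb_j\Big)
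 \le\frac{\norm{f_k}_p^2}{\fn{f_k}^2}\,\sup_E\sum_{j\ge J}b_j^2.
\]
By Dini's theorem, this tends to zero as $J\to\infty$, uniformly in $J'$ and in large $k$. The same holds for $S_k'(b_j')$. So \eqref{opposite} holds in the limit, and this contradicts \eqref{strict}.
\end{proof}

\section{Locally compact groups}\label{sec-global}

\subsection{Auxiliary results}
Let $S$ be a closed connected subgroup of a connected Lie group $G$. Then
\begin{equation}\label{dim}
 n(G)=\begin{cases}n(S)&\text{if $G/S$ is compact},\\ n(S)+\dim G/S&\text{if $G/S$ is contractible}.\end{cases}
\end{equation}
Indeed, $G$ is homotopy equivalent to a maximal compact subgroup, so $\dim G-n(G)$ is the top degree of its homology modulo $2$. By the Serre spectral sequence, this degree is additive in the principal bundle $S\to G\to G/S$.

\begin{lemma}\label{simple}
Let $Q$ be a connected Lie group with simple Lie algebra, not isomorphic to $\SL$. Then $Q$ has a proper closed connected cocompact subgroup.
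\end{lemma}
\begin{proof}
We use the structure theory in \cite[Chapters VI and VII]{Kna}. If $Q$ has finite center, take the solvable Iwasawa factor, which is trivial when $Q$ is compact.

Suppose that the center is infinite, and let $\mathfrak q=\mathfrak k\oplus\mathfrak s$ be a Cartan decomposition. Then $\mathfrak k=[\mathfrak k,\mathfrak k]\oplus\R Z$ with $Z$ central in $\mathfrak k$, and $\mathfrak k$ contains a Cartan subalgebra $\mathfrak t$ of $\mathfrak q$. Also $\dim\mathfrak s>2$, since $\SL$ is the only connected group with Lie algebra $\mathfrak{sl}_2(\R)$ and infinite center. So some noncompact root $\omega$ is not proportional to $\langle Z,\cdot\rangle$, where $\langle\cdot,\cdot\rangle$ is the Killing form. Choose $Y\in\mathfrak t$ with $\omega(Y)=0$ and $\langle Z,Y\rangle\ne0$. Then $\mathfrak k=[\mathfrak k,\mathfrak k]\oplus\R Y$, and $Y$ commutes with a nonzero $X\in\mathfrak s$ lying in the sum of the root spaces of $\pm\omega$.

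The eigenspaces of $\operatorname{ad}X$ with nonnegative eigenvalues span a proper parabolic subalgebra. It contains $Y$ and an Iwasawa subalgebra $\mathfrak a\oplus\mathfrak n$. Being its own normalizer, it has a closed analytic subgroup $P$. The analytic subgroup $K_1$ of $[\mathfrak k,\mathfrak k]$ is compact, and $Q=K_1\exp(\R Y)\exp(\mathfrak a)\exp(\mathfrak n)=K_1P$.
\end{proof}

\subsection{Main result on locally compact groups}
\begin{proof}[Proof of Theorem~\ref{main}]
We first reduce to connected Lie groups. By the Gleason--Yamabe theorem \cite{MZ}, some open subgroup $G'$ has arbitrarily small compact normal subgroups $C$ with $G'/C$ a Lie group. The normalized Haar measure of $C$ gives a central projection, which cuts the von Neumann algebra of $G'$ and its Plancherel weight down to those of $G'/C$. So the two Fourier norms agree on $C$-invariant functions. As $C$ varies, these functions are dense in $L_p(G')$. By Proposition~\ref{subgroup},
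\[
 H_p(G)=H_p(G')=\sup_CH_p\big((G'/C)_0\big).
\]
The connected Lie group $(G'/C)_0\cong G_0/(G_0\cap C)$ has noncompact dimension $n(G)$, and it satisfies (ii) if $G$ does. From now on, $G$ is a connected Lie group.

We prove the upper bound in case (i) by induction on $\dim G$. It is clear for the trivial group. If $G$ has a quotient $\R$, the kernel is connected, and Theorem~\ref{extension} and \eqref{dim} complete the step. Otherwise $\log\Delta=0$, so $G$ is unimodular. Let $N$ be a proper closed connected normal subgroup of maximal dimension. Then $Q=G/N$ has no nontrivial proper closed connected normal subgroup, so it is a circle or has simple Lie algebra. If $Q\cong\SL$, which is contractible, use Theorem~\ref{extension} and \eqref{dim} again. If not, $Q$ has a proper closed connected cocompact subgroup: the trivial one for the circle, and the one from Lemma~\ref{simple} otherwise. Its preimage $S$ has the same properties in $G$. By Proposition~\ref{subgroup}, the induction hypothesis and \eqref{dim},
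\[
 H_p(G)\le H_p(S)\le C_p^{n(S)}=C_p^{n(G)}.
\]

In case (ii), Proposition~\ref{subgroup} and \eqref{dim} allow us to assume that $G$ is amenable. All groups in the induction are then amenable. The quotient $\SL$ never occurs, so the argument works for every $p$.

For the lower bound, let $p\in(1,2)$ be arbitrary and $n=n(G)$. We rescale near a maximal compact subgroup $K$, as is done for Young's inequality in \cite{WY2}. Put $q_1=q$ and $q_2=q_3=q_4=3p>3$, with conjugate exponents $p_j$. Then $\sum_j1/q_j=1$. The norm of $A(G)$ dominates the supremum norm, so H\"older's inequality in the spaces $L_r(\widehat G)$ gives
\begin{equation}\label{holder}
 \big|(f_1\Delta^{r_1})*\cdots*(f_4\Delta^{r_4})(e)\big|\le\prod_{j=1}^4H_{p_j}(G)\norm{f_j}_{p_j},\qquad r_j=\sum_{i<j}\frac1{q_i},
\end{equation}
for $f_j\in C_c(G)$. Give $G/K$ an invariant Riemannian metric with base point $o$, and normalize the Haar measure so that it projects to the Riemannian volume. For $h_j\in C_c([0,\infty))$ put $f_j(g)=h_j(\mathrm{dist}(o,go)/\varepsilon)$. On the supports of these functions, $\Delta=1+O(\varepsilon)$. With $y_0=y_4=o$,
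\[
 f_1*\cdots*f_4(e)=\int_{(G/K)^3}\prod_{j=1}^4h_j\big(\mathrm{dist}(y_{j-1},y_j)/\varepsilon\big)\,dy_1\,dy_2\,dy_3.
\]
Divide \eqref{holder} by $\varepsilon^{3n}$ and let $\varepsilon\to0$ in normal coordinates. Since $\sum_j1/p_j=3$, we obtain, with $h_j$ regarded as radial functions on $\R^n$,
\[
 |h_1*\cdots*h_4(0)|\le\prod_{j=1}^4H_{p_j}(G)\norm{h_j}_{p_j}.
\]
By approximation we may take $\widehat h_j=\gamma^{1/q_j}$. Then the left side is $1$ and $\norm{h_j}_{p_j}=C_{p_j}^{-n}$, so $\prod_jH_{p_j}(G)\ge\prod_jC_{p_j}^n$. For $j\ge2$ we have $p_j<3/2$, and $H_{p_j}(G)\le C_{p_j}^n$ was proved above. Therefore $H_p(G)\ge C_p^n$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bab} K. I. Babenko, \emph{An inequality in the theory of Fourier integrals}, Izv. Akad. Nauk SSSR Ser. Mat. 25 (1961), 531--542.
\bibitem{Bec} W. Beckner, \emph{Inequalities in Fourier analysis}, Ann. of Math. 102 (1975), 159--182.
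\bibitem{BBBCF} J. Bennett, N. Bez, S. Buschenhenke, M. G. Cowling and T. C. Flock, \emph{On the nonlinear Brascamp--Lieb inequality}, Duke Math. J. 169 (2020), 3291--3338.
\bibitem{CMMP} M. G. Cowling, A. Martini, D. M\"uller and J. Parcet, \emph{The Hausdorff--Young inequality on Lie groups}, Math. Ann. 375 (2019), 93--131.
\bibitem{DG} Y. Derriennic and Y. Guivarc'h, \emph{Th\'eor\`eme de renouvellement pour les groupes non moyennables}, C. R. Acad. Sci. Paris S\'er. A 277 (1973), 613--615.
\bibitem{Dix} J. Dixmier, \emph{Sur la repr\'esentation r\'eguli\`ere d'un groupe localement compact connexe}, Ann. Sci. \'Ecole Norm. Sup. (4) 2 (1969), 423--436.
\bibitem{Her} C. Herz, \emph{Harmonic synthesis for subgroups}, Ann. Inst. Fourier 23 (1973), no. 3, 91--123.
\bibitem{Hil} M. Hilsum, \emph{Les espaces $L^p$ d'une alg\`ebre de von Neumann d\'efinies par la d\'eriv\'ee spatiale}, J. Funct. Anal. 40 (1981), 151--169.
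\bibitem{HT} D. Huang and J. A. Tropp, \emph{From Poincar\'e inequalities to nonlinear matrix concentration}, arXiv:2006.16561.
\bibitem{Iwa} K. Iwasawa, \emph{On some types of topological groups}, Ann. of Math. 50 (1949), 507--558.
\bibitem{JW} M. Junge and J. Wang, \emph{Generalized Poincar\'e inequality for quantum Markov semigroups}, arXiv:2601.06005.
\bibitem{KR} A. Klein and B. Russo, \emph{Sharp inequalities for Weyl operators and Heisenberg groups}, Math. Ann. 235 (1978), 175--194.
\bibitem{Kna} A. W. Knapp, \emph{Lie groups beyond an introduction}, 2nd ed., Birkh\"auser, 2002.
\bibitem{Kun} R. A. Kunze, \emph{$L_p$ Fourier transforms on locally compact unimodular groups}, Trans. Amer. Math. Soc. 89 (1958), 519--540.
\bibitem{MZ} D. Montgomery and L. Zippin, \emph{Topological transformation groups}, Interscience, 1955.
\bibitem{QX} H. Qiu and X. Xiong, \emph{Noncommutative sharp Hausdorff--Young inequalities}, arXiv:2609.10424.
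\bibitem{Rob} G. Robertson, \emph{Crofton formulae and geodesic distance in hyperbolic spaces}, J. Lie Theory 8 (1998), 163--172.
\bibitem{Sat} T. Satomi, \emph{Inequality on the optimal constant of Young's convolution inequality for locally compact groups and their closed subgroups}, arXiv:2302.01084.
\bibitem{Tak} M. Takesaki, \emph{Theory of operator algebras II}, Springer, 2003.
\bibitem{Ter} M. Terp, \emph{$L^p$ Fourier transformation on non-unimodular locally compact groups}, Adv. Oper. Theory 2 (2017), 547--583.
\bibitem{WY1} J. Wu and F. Yang, \emph{Sharp Hausdorff--Young inequalities for solvable and semisimple Lie groups}, arXiv:2611.02597.
\bibitem{WY2} J. Wu and F. Yang, \emph{Sharp Young inequalities on locally compact groups}, arXiv:2612.03250.
\bibitem{Zuk} A. \.Zuk, \emph{Property (T) and Kazhdan constants for discrete groups}, Geom. Funct. Anal. 13 (2003), 643--670.
\end{thebibliography}
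\end{document}
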